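\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Cp}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Kk}{K}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
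\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Isom}{Isom}

\title{Mostow rigidity for fundamental group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a closed oriented hyperbolic 3-manifold $M$ is determined by the Calabi-Yau algebra $k[\pi_1(M)]$, for any field $k$ of characteristic zero. More precisely, every Morita equivalence between this algebra and the group algebra of an arbitrary group comes from a group isomorphism and a character. So the category of local systems on $M$ determines $M$ without its tensor product, and the Picard group of the algebra is $\Hom(\pi_1(M),k^\times)\rtimes\Isom(M)$. The proof uses the fundamental class to realise an equivalence by $p$-adic measures on $\PGL_2$, and then uses expansion and the product formula to show that these measures have finite support.
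\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Fundamental group algebras of closed oriented aspherical 3-manifolds are among the basic examples of Calabi-Yau algebras \cite{Ginz}. Their modules are local systems, the objects that a Donaldson-Thomas theory of 3-manifolds should count. Davison \cite{Dav} showed that in the hyperbolic case these algebras do not come from superpotentials, the obstruction being the fundamental class. This leaves open how much of the manifold the algebra retains. A group can be recovered from its group algebra together with the coproduct, but noncommutative geometry sees only the algebra, and sees it only up to Morita equivalence.
\smallbreak
We show that for hyperbolic 3-manifolds nothing is lost. Our main result, Theorem \ref{main}, is the following. \emph{Let $M$ be a closed oriented hyperbolic 3-manifold, let $k$ be a field of characteristic zero, and let $H$ be any group. Then every Morita equivalence between $k[H]$ and $k[\pi_1(M)]$ is induced by an isomorphism $H\cong\pi_1(M)$ and a character.} The starting point of the proof is the same fundamental class that obstructs a superpotential.
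\smallbreak
The theorem solves the isomorphism problem for the group algebras of these groups in characteristic zero. For torsion-free groups the usual approach to this problem, going back to Higman \cite{Hig}, is to show that all units are scalar multiples of group elements. This is known when $\pi_1(M)$ is left-orderable, for instance when $b_1(M)>0$ \cite{BRW}, and when the injectivity radius is large \cite{Dz}. These methods do not cover the Weeks manifold, whose group is not even diffuse \cite{KR}, and the unit conjecture is false in general, also over $\Cp$ \cite{Gar}. Moreover, knowing the units would not decide the question for Morita equivalences, since an invertible bimodule need not be free. Our proof makes no assumption about units.
\smallbreak
There are two neighbouring kinds of rigidity theorem. Xu \cite{Xu} proves that lattices in $\PSL_2(\Cp)$ are distinguished from each other by their finite quotients. We do not use this, and it is not clear in advance that a group algebra over a field detects finite quotients. Ioana, Popa and Vaes \cite{IPV} prove that certain wreath products are determined by their von Neumann algebras. Our statement has the same form as theirs, although our equivalences need not preserve any involution.

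\subsection{Structure of the paper}
Section 2 fixes notation and lists the known properties of $\pi_1(M)$ that we need.
\smallbreak
In Section 3 we transport the fundamental class through algebraic K-theory. The volume rigidity theorem of Bucher, Burger and Iozzi then embeds $H$ in $\PGL_2$, in such a way that the equivalence preserves the algebraic representations of $\PGL_2$.
\smallbreak
In Section 4 we apply a theorem of Roggenkamp and Scott to realise the equivalence by $p$-adic measures, at all but finitely many primes.
\smallbreak
Section 5 treats the remaining places, which are the main difficulty in working over a field. Using expansion in congruence quotients, we bound the $n$th moments of our measures by $\exp(o(n\log n))$ at every place.
\smallbreak
In Section 6 we compare this bound with the divisibility by factorials that comes from Section 4, and deduce that the measures have finite support. The main results follow in Section 7. Section 8 discusses derived equivalences.

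\section{Definitions and notation}
\subsection{Standing conventions}
Throughout, $M$ is a closed connected oriented hyperbolic 3-manifold, $G=\pi_1(M)$, and $k$ is a field of characteristic zero. We fix $\Qb\subset\Cp$ and a lift $G\subset\SL_2(\Qb)$ of the holonomy. The group $G$ embeds in $\PGL_2$ as a Zariski dense subgroup. No nontrivial element has a root of unity as an eigenvalue, and the centre of $k[G]$ is $k$.

In a finitely generated group, $|g|$ denotes one plus the word length. The coefficient of $g$ in an element $a$ of a group algebra is $a_g$. The letters $C$ and $c$ in estimates denote positive constants that may change from line to line.

Let $V_n$ be the $n$th symmetric power of the standard representation of $\SL_2$. For even $n$ we regard it as the representation $\Sym^n\otimes\det^{-n/2}$ of $\PGL_2$, with the invariant form $\langle u^n,w^n\rangle=\det(u,w)^n$. Its character is a polynomial of degree $n/2$ in
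\[
t(x):=\tr(x)^2/\det(x).
\]

\subsection{Some properties of $G$}
Let $K$ be any number field with $G\subset\SL_2(K)$. We use the following known results.
\begin{enumerate}
\item[(G1)] The assembly map $\Ho_*(M;\mathbf{K}(k))\to\Kk_*(k[G])$ is an isomorphism \cite{BLR}. In particular, finitely generated projective $k[G]$-modules are stably free.
\item[(G2)] Every nonzero $a\in\Cp[G]$ acts injectively on $\ell^2(G)$. This is a case of the Atiyah conjecture, see \cite{KL}. In particular $k[G]$ is a domain.
\item[(G3)] If $a\in\Cp[G]$ is supported on elements with $|g|\leq r$, then its operator norm on $\ell^2(G)$ is at most $Cr^C\|a\|_2$ (rapid decay, \cite{Jol}, \cite{dlH}).
\item[(G4)] For almost all primes $\pp$ of $K$ above completely split primes $p$, reduction maps $G$ onto $\SL_2(\FF_p)$, and these quotients form a family of expanders (\cite{BG}, and the proof of \cite[Proposition 3.1]{LLR}).
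\end{enumerate}
Let $\mathcal{S}$ be the family of Steinberg representations of the quotients in (G4). Its members have dimension $p$, are absolutely irreducible, and are defined over $\QQ$. Their characters are bounded by $1$ away from the centre. We will discard finitely many members of $\mathcal{S}$ when convenient.

If the normalized characters of finite-dimensional unitary representations $\sigma_i$ tend to zero on $G\setminus\{1\}$, then the spectral measures of $\sigma_i(a^*a)$ converge weakly to the spectral measure on $\ell^2(G)$, because their moments converge. So (G2) gives
\begin{equation}\label{kernel}
\dim\ker\sigma_i(a)/\dim\sigma_i\to0\qquad\text{for }0\neq a\in\Cp[G].
\end{equation}
This applies in particular to $\mathcal{S}$. The next lemma is the passage from a spectral gap to expansion of subspaces, as in \cite{LZ}.

\begin{lem}\label{mixing}
There is a constant $C$ with the following property. Let $0<\delta\leq1/2$, let $\sigma\in\mathcal{S}$ have dimension $p$, and let $Y\colon E\to\sigma$ and $Y'\colon\sigma\to E'$ be maps of Hilbert spaces, of norm at most $1$ and squared Hilbert-Schmidt norm at least $\delta p$. Then $\|Y'\sigma(x)Y\|\geq\delta/2$ for some $x\in G$ with $|x|\leq C\log(1/\delta)$.
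\end{lem}
\begin{proof}
By (G4), a lazy random walk on $G$ acts on the traceless endomorphisms of $\sigma$ with norm at most some $\theta<1$ independent of $\sigma$. After $l$ steps, the expectation of
\[
\|Y'\sigma(x)Y\|_{\mathrm{HS}}^2=\tr\big(\sigma(x)YY^*\sigma(x)^{-1}Y'^*Y'\big)
\]
is therefore at least $(\delta^2-\theta^l)p$. Take $\theta^l\leq\delta^2/2$, and note that $Y'\sigma(x)Y$ has rank at most $p$.
\end{proof}

\subsection{Morita equivalences}
Let $H$ be a group. A ($k$-linear) Morita equivalence consists of a $(k[H],k[G])$-bimodule $P$, a $(k[G],k[H])$-bimodule $Q$, and associative pairings
\[
P\otimes_{k[G]}Q\cong k[H],\qquad Q\otimes_{k[H]}P\cong k[G].
\]
We write $b$ for elements of $P$, $b'$ for elements of $Q$, and $bb'$, $b'b$ for the pairings. Both bimodules are finitely generated projective on either side, and they are dual to each other. Put $F=P\otimes_{k[G]}-$. For a finite-dimensional $G$-module $W$ we have
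\begin{equation}\label{cyclic}
\tr(b'b\mid W)=\tr(bb'\mid FW).
\end{equation}
Equivalently, we may write $P=e\,k[G]^m$ for a full idempotent $e$, and give an isomorphism $\psi\colon k[H]\to e\Mat_m(k[G])e$.

\begin{defn}
The equivalence is \emph{standard} if there are an isomorphism $\alpha\colon H\to G$, a character $\chi\colon H\to k^\times$, and a free generator $u$ of the right module $P$, such that $hu=\chi(h)u\alpha(h)$ for all $h\in H$.
\end{defn}

\begin{lem}\label{spreadout}
The module $P$ is stably free of rank one over $k[G]$, and $F$ preserves dimensions. The group $H$ is finitely generated, and the equivalence is defined over a finitely generated subring of $k$.
\end{lem}
\begin{proof}
By (G1), $P$ is stably free of some rank $r$, so $\dim FW=r\dim W$. The trivial $H$-module is of the form $FW$ with $W$ finite-dimensional, so $r=1$.

Next we use an argument of Montgomery and Small \cite{MS}. Write $1=\sum x_iey_i$ in $\Mat_m(k[G])$. Inserting this identity between the letters of a word shows that $e\Mat_m(k[G])e$ is generated by the elements $eysxe$, where $y\in\{1,y_i\}$, $x\in\{1,x_i\}$, and $s$ runs over $1$, the matrix units, and a finite symmetric generating set of $G$. So $H$ is finitely generated. Choose a finitely generated ring $S\subset k$ over which $e$, $x_i$, $y_i$ and $\psi(H)$ are defined, and such that the elements $eysxe$ lie in $\psi(S[H])$. Then $\psi\colon S[H]\to e\Mat_m(S[G])e$ is an isomorphism and $e$ is full over $S$.
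\end{proof}

After twisting by a character, we may assume that $F$ takes the trivial module to the trivial module. \emph{In Sections 3--6 we assume this, and we take $k=\Qb$.} The equivalence is then defined over $\OO_K[1/d_0]$, for a number field $K$ and an integer $d_0$, both of which we enlarge as needed. We write $P$ and $Q$ also for the $K$-forms, and we may assume that $P$ is stably free over $\OO_K[1/d_0][G]$.

\section{The fundamental class}
\subsection{Volumes of representations}
For a group $\Gamma$, a class $\zeta\in\Ho_3(\Gamma;\QQ)$ and a complex representation $W$ of dimension $m$, let $\beta(\zeta,W)$ be the value on $\zeta$ of the pullback of the Borel class in $\Ho^3_{\mathrm{cont}}(\PGL_m(\Cp);\mathbb{R})$. We normalize so that $\beta([M],V_1)=\vol(M)$.

\begin{thm}[{\cite[Theorems 1 and 2]{BBI}}]\label{bbi}
If $\dim U=2$ then $\beta(\zeta,\Sym^nU)=\binom{n+2}{3}\beta(\zeta,U)$. If a representation $W$ of $G$ has dimension $n+1$ and $\beta([M],W)=\binom{n+2}{3}\vol(M)$, then $W\cong\chi\otimes V_n$ for a character $\chi$.
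\end{thm}
The equality case in \cite{BBI} also allows the complex conjugate of $V_n$, but its invariant has the opposite sign.

\begin{prop}\label{volume}
There is a class $\zeta\in\Ho_3(H;\QQ)$ such that $\beta(\zeta,FW)=\beta([M],W)$ for every finite-dimensional $k[G]$-module $W$.
\end{prop}
\begin{proof}
We tensor all K-groups with $\QQ$. Let $A\colon\Ho_i(\Gamma;\QQ)\to\Kk_i(k[\Gamma])$ be the assembly map. A representation $W$ of $\Gamma$ induces $W_*\colon\Kk_i(k[\Gamma])\to\Kk_i(k)$. The class $W_*A(\zeta)$ is the primitive part of the image of $\zeta$ in $\Ho_3(\GL(k);\QQ)$. The Borel class is stable and primitive, so
\[
\reg(W_*A(\zeta))=\beta(\zeta,W),
\]
where $\reg$ is the Borel regulator.

We have $\Ext^3_{k[H]}(k,k)\cong\Ext^3_{k[G]}(k,k)=k$, so there is a nonzero $\zeta\in\Ho_3(H;\QQ)$. Let $\zeta'\in\Kk_3(k[G])$ correspond to $A(\zeta)$ under the equivalence, so that $W_*\zeta'=(FW)_*A(\zeta)$. By (G1), $\zeta'$ is the sum of a rational multiple $rA([M])$ and of products $A(z)\cdot y$ with $z\in\Ho_i(M;\QQ)$, $y\in\Kk_{3-i}(k)$ and $i<3$.

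The Dennis trace to $k$-linear Hochschild homology kills these products, because $\HH_j(k)=0$ for $j>0$. It is Morita invariant, and it takes $A(\zeta)$ to the nonzero class of $\zeta$ in the constant loop summand of $\HH_3(k[H])$ (see \cite{Lod}). Hence $r\neq0$, and we rescale $\zeta$ so that $r=1$.

Now $W_*(A(z)\cdot y)=W_*A(z)\cdot y$. This vanishes for $i=1,2$, since $\Kk_2(\Qb)=0$. For $i=0$ it is proportional to $\dim W$. So $\beta(\zeta,FW)-\beta([M],W)$ is a constant multiple of $\dim W$, and the trivial module shows that the constant is zero.
\end{proof}

\subsection{Algebraic representations are preserved}
\begin{prop}\label{algebraic}
There is an embedding $H\subset\PGL_2(K)$ with Zariski dense image such that $FV_n\cong V_n$ for all even $n$.
\end{prop}
\begin{proof}
Put $U=FV_1$, and for even $n$ put $U_n=\Sym^nU\otimes(\det U)^{-n/2}$. By Proposition \ref{volume} and Theorem \ref{bbi}, we have $F^{-1}U_n\cong\chi_n\otimes V_n$ for a character $\chi_n$ of $G$, and $\chi_0=1$. The values of $\chi_n$ lie in $K$, since the character of $V_n$ does not vanish on $G$.

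Let $\pp$ be a large prime as in (G4). The group $\GL_2(\FF_p)$ multiplies $X^pY-XY^p$ by the determinant, and it fixes the Dickson invariant of degree $p^2-p$. So $U_d$ has a nonzero invariant modulo $\pp$ for $d=2p+2$ and for $d=p^2+1$. Multiplication by this invariant embeds $U_n$ in $U_{n+d}$ modulo $\pp$. Applying $F^{-1}$, we see that the reductions of $\chi_n\otimes V_n$ and $\chi_{n+d}\otimes V_{n+d}$ share a composition factor. Hence $\chi_n\equiv\chi_{n+d}$ modulo $\pp$ on the kernel of $G\to\SL_2(\FF_p)$, and so on all of $G$, as $\SL_2(\FF_p)$ is perfect. The two values of $d$ have greatest common divisor $2$. Thus $\chi_n\equiv1$ modulo infinitely many primes, and $\chi_n=1$.

Regular functions separate the points of $\PGL_2$, so $k[G]$ acts faithfully on $\bigoplus_{n\text{ even}}V_n$. Hence $k[H]$ acts faithfully on $\bigoplus U_n$, and $H\to\PGL(U)$ is injective. The image is Zariski dense because every $U_n$ is irreducible.
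\end{proof}

\emph{From now on $n$ is always even.} The characters of the $V_n$ span the polynomials in $t$. So \eqref{cyclic} gives, for every $\tau\in K$,
\begin{equation}\label{traces}
\sum_{t(g)=\tau}(b'b)_g=\sum_{t(h)=\tau}(bb')_h.
\end{equation}
Since the two pairings are surjective, it follows that $t(G)=t(H)$.

\section{The equivalence at a good prime}
\subsection{Congruence quotients}
For a prime $\pp$ of $K$ above $p$, write $\OO$ for the ring of integers of $K_\pp$. Let $\OO_0$ be the ring of integers in the closure of the field $\QQ(t(G))=\QQ(t(H))$, and let $q$ be the order of its residue field. Call $\pp$ \emph{good} if it is unramified, $p\geq7$, $p\nmid d_0$, and each of the closures $\Gb,\Hb$ lies in $\PGL_2(\OO)$ and is conjugate there to $\PSL_2(\OO_0)$ or $\PGL_2(\OO_0)$. By strong approximation \cite{Wei}, almost all primes are good.

Fix a good prime, and let $\Gb_r,\Hb_r$ be the images of $G,H$ modulo $p^r$. A representation of $\Gb$ is \emph{smooth} if it factors through some $\Gb_r$, and the least such $r$ is its \emph{level}.

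\begin{lem}\label{levels}
For every $r\geq1$, the functor $F$ induces a bijection between the irreducible representations of $\Gb_r$ and those of $\Hb_r$.
\end{lem}
\begin{proof}
Let $f\colon\OO_0\to\Qb$ be locally constant. Expand $f\circ t$ in smooth irreducible characters, as $\sum c_\sigma\tr\sigma$ on $\Gb$ and as $\sum c'_{\sigma'}\tr\sigma'$ on $\Hb$. By \eqref{cyclic} and \eqref{traces} we have $\sum c_\sigma\tr F\sigma=\sum c'_{\sigma'}\tr\sigma'$ on $H$. By linear independence of characters, $F\sigma$ is a smooth representation of $\Hb$ whenever $c_\sigma\neq0$.

Any given $\sigma$ occurs for some $f$. Indeed, let $\Psi$ be an additive character of $\OO_0$ of large conductor, and put $f(\tau)=\Psi(\tau-4)$ for $\tau\equiv4$ modulo $p$, and $f(\tau)=0$ otherwise. On the set where $t\equiv4$, the only critical point of $t$ is the identity, and it is nondegenerate. By $p$-adic stationary phase, $c_\sigma=\int f(t(x))\tr\sigma(x^{-1})\,dx$ equals $\dim\sigma$ times a nonzero Gauss integral. The same argument applies to $\Hb$, so $F$ matches the smooth irreducible representations of the two groups.

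It remains to see that dimension determines level. By Shalika's classification \cite{Sha}, an irreducible representation of $\SL_2(\OO_0)$ of level at most $r$ has dimension at most $q^{r-1}(q+1)$, and one of greater level has dimension at least $q^{r-1}(q^2-1)/2$. Passing from $\PSL_2$ to $\PGL_2$ at most doubles dimensions. As $q\geq7$, for both groups the level is at most $r$ exactly when the dimension is at most $2q^{r-1}(q+1)$.
\end{proof}

\begin{thm}[Roggenkamp and Scott, see the $\mathrm{F}^*$-Theorem in \cite{Her}]\label{fstar}
Let $\Gamma$ be a finite group with a normal $p$-subgroup $\Gamma_0$ containing its own centralizer. If an automorphism of $\OO[\Gamma]$ preserves the augmentation ideal and the kernel of $\OO[\Gamma]\to\OO[\Gamma/\Gamma_0]$, then it takes $\Gamma$ to a conjugate of $\Gamma$ by a unit.
\end{thm}

\subsection{Measures}
By a \emph{measure} on a profinite set we mean a bounded finitely additive $K_\pp$-valued function on the open compact subsets. Measures on $\PGL_2(\OO)$ form an algebra under convolution, which contains $K_\pp[G]$ and $K_\pp[H]$.

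\begin{prop}\label{measures}
At a good prime there are injective bimodule maps $b\mapsto\mu_b$ and $b'\mapsto\mu_{b'}$ from $P\otimes K_\pp$ and $Q\otimes K_\pp$ to the measures on $\PGL_2(\OO)$, such that
\[
\mu_b*\mu_{b'}=bb',\qquad\mu_{b'}*\mu_b=b'b.
\]
Integral elements give $\OO$-valued measures. There is also a continuous isomorphism $\alpha\colon\Hb\to\Gb$ such that $FW\cong W\circ\alpha$ for every continuous finite-dimensional representation $W$ of $\Gb$ over $K_\pp$.
\end{prop}
\begin{proof}
Let $P_r$ be the base change of the integral form of $P$ to $\OO[\Gb_r]$. It is stably free of rank one over a semilocal ring, so it is free of rank one. The map $\OO[H]\to\End_{\Gb_r}(P_r)$ is surjective because $P$ is projective. By Lemma \ref{levels} it induces an isomorphism $\OO[\Hb_r]\cong\End_{\Gb_r}(P_r)$. A generator of $P_r$ thus gives an isomorphism $\OO[\Hb_r]\cong\OO[\Gb_r]$, which matches the augmentation ideals and the kernels of reduction to level one.

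In particular the two finite groups have the same order. So they are isomorphic, compatibly with reduction modulo $p$. For $r\geq2$ the kernel of reduction contains its centralizer, since $\PGL_2(\FF_q)$ acts faithfully on its Lie algebra. By Theorem \ref{fstar}, the set of generators $u_r$ of $P_r$ with $\Hb_ru_r=u_r\Gb_r$ is nonempty. These sets are compact and form an inverse system. Hence $\varprojlim P_r$ has a free generator $u$ over $\OO[[\Gb]]$ such that $hu=u\alpha(h)$, for a continuous isomorphism $\alpha$. This proves the last assertion.

It follows that $V_2\circ\alpha\cong V_2$. These representations are absolutely irreducible modulo $\pp$, so an intertwiner preserves both the invariant form and the standard lattice up to scalars. Since $\mathrm{GO}_3=\mathbb{G}_m\times\PGL_2$, we get $\alpha(h)=x^{-1}hx$ for some $x\in\PGL_2(\OO)$. For $b=u\lambda$ put $\mu_b=x*\lambda$, and put $\mu_{b'}=(b'u)*x^{-1}$. Then $\mu_{b'}*\mu_b=b'b$. Also $(bb')u=u\lambda(b'u)$, so $\alpha(bb')=\lambda(b'u)$, which gives the other identity. The maps are injective because the pairings are nondegenerate.
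\end{proof}

We record two consequences. First, for $\sigma\in\mathcal{S}$ attached to a good prime, $\sigma'=\sigma\circ\alpha$ is a representation of $H$ with finite image, defined over $\QQ$, and
\begin{equation}\label{twists}
F(\sigma\otimes V_n)\cong\sigma'\otimes V_n\qquad\text{for all }n.
\end{equation}
This holds over $K_\pp$, and hence over $K$. Just as for \eqref{traces}, we deduce that
\begin{equation}\label{refined}
\sum_{t(g)=\tau}(b'b)_g\tr\sigma(g)=\sum_{t(h)=\tau}(bb')_h\tr\sigma'(h).
\end{equation}

Second, fix isomorphisms $P\otimes_{K[G]}V_n\cong V_n$ over $K$. Each $b\in P$ then defines $b^{(n)}\in\End(V_n)$, and each $b'\in Q$ defines $b'^{(n)}\in\End(V_n)$ by the rule $b'^{(n)}b^{(n)}=V_n(b'b)$. By Schur's lemma, these differ from $V_n(\mu_b)$ and $V_n(\mu_{b'})$ by mutually inverse scalars. So at every good prime
\begin{equation}\label{global}
b^{(n)}\otimes b'^{(n)}=V_n(\mu_b)\otimes V_n(\mu_{b'}).
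\end{equation}
The left hand side does not depend on the prime.

\section{Growth at an arbitrary place}
In this section we fix an absolute value on $\Qb$ extending a place $v$ of $K$, and constants may depend on it. Let $\|x\|$ be the operator norm of a determinant one lift of $x\in\PGL_2$. If $v$ is archimedean, give $V_n$ its Hilbert norm as a subspace of $V_1^{\otimes n}$. Otherwise use the maximum of the coefficients. In both cases $\|V_n(x)\|=\|x\|^n$. For $a\in K[G]$ put
\[
R(a)=\max\{\|g\|:g\in\supp a\},\qquad R(0)=0.
\]

Fix an expression $1=\sum_ib_ib_i'$ in $K[H]$. Given $b,b'$, insert this expression between the letters of a word for $h$. We find that the element $a=b'hb$ satisfies
\begin{equation}\label{crude}
|g|\leq C|h|\quad\text{and}\quad e^{-C|h|}\leq|a_g|\leq e^{C|h|}\qquad\text{for }g\in\supp a.
\end{equation}
The lower bound follows from the product formula, as the upper bound holds at every place, and the coefficients are integral outside a fixed finite set of places.

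Our first aim is to compare $R(b'hb)$ with $\|h\|$. If $G$ is bounded at $v$ then $R$ is bounded, and Propositions \ref{finiteplace} and \ref{infiniteplace} below are trivial. In their proofs we therefore assume that $G$ is unbounded. By Burnside's theorem its traces are then unbounded, so some $\gamma\in G$ has an eigenvalue $\lambda$ with $|\lambda|>1$. Let $\xi$ and $\eta$ be an eigenvector and an eigencovector for $\lambda$, defined over $\Qb$, with $\eta(\xi)=1$. In a torsion-free Kleinian group no element takes one fixed point of $\gamma$ to the other. So $\eta(x\xi)\neq0$ for all $x\in G$, and the product formula gives
\begin{equation}\label{liouville}
|\eta(x\xi)|\geq e^{-C|x|}.
\end{equation}

\subsection{Finite places}
\begin{prop}\label{finiteplace}
Let $v$ be finite, and fix $b,b'$. Then $R(b'hb)\leq C\|h\|$ for all $h\in H$.
\end{prop}
\begin{proof}
Let $a=b'hb\neq0$. Fix a finite set $B\subset G$ such that $B\xi$ spans $V_1$ and $\eta B$ spans its dual. There are $u,u'\in B$ with
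\[
\rho:=\max\{|\eta(g\xi)|:g\in\supp(uau')\}\geq cR(a).
\]
Let $a_0$ be the sum of the terms of $uau'$ at which the maximum is attained. Let $X\subset G$ be the ball given by Lemma \ref{mixing} for $\delta=1/4$, and put $s_x=\gamma^lx\gamma^l$ for $x\in X$.

We claim that for a large $l$, independent of $h$, and for all $g_i\in\supp(uau')$ and $x_i\in X$,
\begin{equation}\label{top}
|\tr(g_1s_{x_1}\cdots g_ms_{x_m})|\leq\Pi:=\prod_{i=1}^m\rho\,|\lambda|^{2l}|\eta(x_i\xi)|,
\end{equation}
with equality exactly when every $g_i$ lies in $\supp a_0$. To see this, expand the trace in an eigenbasis of $\gamma$. The entries of $g_i$ are at most $C\rho$, and those of $x_i$ are at most $C|\eta(x_i\xi)|$. The term that uses the eigenvalue $\lambda^l$ in all $2m$ positions has absolute value $\prod|\eta(g_i\xi)||\lambda|^{2l}|\eta(x_i\xi)|$. A term that uses $\lambda^{-l}$ in $j\geq1$ positions is at most $(C^2|\lambda|^{-2l})^j\Pi$, which is less than $\Pi$ for large $l$. The ultrametric inequality proves the claim.

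Next, use any complex embedding of $K$. By \eqref{kernel}, choose $\sigma\in\mathcal{S}$, of dimension $p$, with $\dim\ker\sigma(a_0)\leq p/2$. If $E\subset\sigma$ has dimension at least $p/4$, then $\sum_{x\in X}\sigma(s_x)E$ has codimension less than $p/4$, by Lemma \ref{mixing}. So $\sum_x\sigma(a_0s_x)E$ again has dimension at least $p/4$. The nonunital algebra generated by the $\sigma(a_0s_x)$ is therefore not nilpotent. In characteristic zero this implies that
\[
\tr\sigma(a_0s_{x_1}\cdots a_0s_{x_m})\neq0
\]
for some $m\geq1$ and some $x_i\in X$.

Put $A=uau's_{x_1}\cdots uau's_{x_m}$. By \eqref{top}, there is a $\tau$ with $|\tau|=\Pi^2$ and $\sum_{t(g)=\tau}A_g\tr\sigma(g)\neq0$. Moving the initial factor $ub'$ of $A$ to the end gives
\[
A'=hy_{x_1}\cdots hy_{x_m},\qquad y_x=bu's_xub'\in K[H].
\]
By \eqref{refined}, $\tau$ is a value of $t$ on $\supp A'$. The $y_x$ belong to a finite set independent of $h$. Hence $(cR(a))^{2m}\leq|\tau|\leq(C\|h\|)^{2m}$.
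\end{proof}

\subsection{Archimedean places}
\begin{prop}\label{infiniteplace}
Let $v$ be archimedean, and fix $b,b'$ and $\epsilon>0$. Then $R(b'hb)\leq C_\epsilon e^{\epsilon|h|}\|h\|$ for all $h\in H$.
\end{prop}
\begin{proof}
Fix $n\geq2$. Until the last paragraph, constants may depend on $n$, but not on $\sigma$, $\delta$ or $h$. Let $\sigma\in\mathcal{S}$ have dimension $p$, and give $W=\sigma\otimes V_n$ its product Hilbert norm. By \eqref{twists}, $P\otimes_{K[G]}W$ has a Hilbert norm for which $h$ has operator norm $\|h\|^n$. Choose a finite set $\mathcal{B}\ni b$ that generates $P$ as a left module, and define a second Hilbert norm on $W$ by
\[
N(w)^2=\sum_{\tilde b\in\mathcal{B}}\|\tilde b\otimes w\|^2.
\]
Each $g\in G$ has $N$-norm at most $e^{C|g|}$. The element $a=b'hb$ has $N$-norm at most $C\|h\|^n$, because $\tilde b\otimes aw=(\tilde bb')h(b\otimes w)$.

We show that the two norms are nearly proportional on most of $W$. Choose an orthonormal basis of $W$ that is orthogonal for $N$, and order it by decreasing $N$-length. Let $0<\delta\leq1/2$ and $j=\lceil\delta p\rceil$. Let $\pi_+$ and $\pi_-$ be the projections onto the spans of the first $j$ and the last $j$ vectors. Let $\nu_+$ be the $j$th largest length and $\nu_-$ the $j$th smallest. We claim that
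\begin{equation}\label{tight}
\nu_+\leq\delta^{-C}\nu_-.
\end{equation}

Fix a finite set $B\subset G$ such that $B\xi^n$ spans $V_n$ and $\eta^nB$ spans its dual. For suitable $u,u'\in B$, the operators
\[
Y=(1\otimes\eta^n)u\pi_-\colon W\to\sigma,\qquad Y'=\pi_+u'(1\otimes\xi^n)\colon\sigma\to W
\]
have norm at most $C$ and squared Hilbert-Schmidt norm at least $c\delta p$. For any $l$, Lemma \ref{mixing} gives an $x$ with $|x|\leq C\log(1/\delta)$ and $\|Y'\sigma(\gamma^lx\gamma^l)Y\|\geq c\delta$, with constants independent of $l$. For $g=u'\gamma^lx\gamma^lu$ we have
\[
\lambda^{-2ln}\pi_+g\pi_-=\eta(x\xi)^n\,Y'\sigma(\gamma^lx\gamma^l)Y+O\big(e^{C|x|}|\lambda|^{-2l}\big).
\]
Take $l$ to be a large multiple of $\log(1/\delta)$. By \eqref{liouville} we get $\|\pi_+g\pi_-\|\geq\delta^C$, with $|g|\leq C\log(1/\delta)$. So some unit vector $w$ in the image of $\pi_-$ satisfies $\delta^C\nu_+\leq N(gw)\leq e^{C|g|}\nu_-$. This proves \eqref{tight}.

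On the subspace where $\pi_+w=0$ and $\pi_-aw=0$, we have
\[
\nu_-\|aw\|\leq N(aw)\leq C\|h\|^n\nu_+\|w\|.
\]
So at most $2j$ singular values of $a$ on $W$ exceed $s:=\delta^{-C}\|h\|^n$. Now let $p\to\infty$. The counting measure of the singular values, divided by $p$, converges weakly to the singular value distribution of $\sum a_g\,g\otimes V_n(g)$ on $\ell^2(G)\otimes V_n$. This distribution has total mass $n+1$, and mass at most $2\delta$ on $(s,\infty)$. Its second moment is
\[
D=\sum_g|a_g|^2\|V_n(g)\|_{\mathrm{HS}}^2.
\]
By (G3) and \eqref{crude}, the squared operator norm is at most $C|h|^CD$. Hence
\[
D\leq(n+1)s^2+2\delta\,C|h|^CD.
\]
Choosing $\delta$ so that the last term is $D/2$, we get $|a_g|\,\|g\|^n\leq C|h|^C\|h\|^n$ for all $g$.

By the lower bound in \eqref{crude}, we conclude that
\[
R(a)\leq\big(C_n|h|^{C_n}\big)^{1/n}e^{C_0|h|/n}\|h\|,
\]
where $C_0$ does not depend on $n$. Take $n>2C_0/\epsilon$.
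\end{proof}

\subsection{The size of the intertwiners}
We need an elementary estimate.
\begin{lem}\label{products}
Let $\omega\in\Qb$ satisfy $|\omega|=1$ and not be a root of unity. Then $\prod_{i=1}^m|1-\omega^i|\geq e^{-Cm}$.
\end{lem}
\begin{proof}
If $v$ is finite, then $|1-\omega^i|\geq c|i|_v$ and $|m!|_v\geq e^{-Cm}$. Otherwise write $\omega=\exp(2\pi\sqrt{-1}\,\theta)$, and choose coprime integers $r,s$ with $1\leq s\leq2m$ and $|s\theta-r|\leq1/2m$. For $i\leq m$ not divisible by $s$ we have $\dist(i\theta,\ZZ)\geq\frac12\dist(ir/s,\ZZ)$. The product of these bounds over a full period is at least $e^{-Cs}$, by Stirling's formula. For each of the at most $m/s$ multiples $i$ of $s$ we have $\dist(i\theta,\ZZ)\geq|s\theta-r|\geq e^{-Cs}$, by the product formula applied to $1-\omega^s$.
\end{proof}

\begin{prop}\label{growth}
At every place, and for all $b,b'$, we have $\|b^{(n)}\|\,\|b'^{(n)}\|\leq\exp(o(n\log n))$.
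\end{prop}
\begin{proof}
Define a norm on $V_n$ by $N(y)=\max_i\|b_i'^{(n)}y\|$, and let $\Delta_n$ be the ratio of its supremum to its infimum on unit vectors. We have $\|b'^{(n)}y\|\leq e^{O(n)}N(y)$, since $b'=\sum(b'b_i)b_i'$. We also have $N(b^{(n)}y)\leq e^{O(n)}\|y\|$. So it suffices to bound $\Delta_n$. From $b_i'h=\sum_j(b_i'hb_j)b_j'$ and \eqref{crude} we get
\begin{equation}\label{opnorm}
N(hy)\leq e^{C|h|}\max_{i,j}R(b_i'hb_j)^n\,N(y).
\end{equation}

\emph{Case 1: $v$ is finite, or $G$ is bounded at $v$.} Some nontrivial element of $G$ is bounded at $v$. For finite $v$ this is because $G$ is not free, and so cannot act freely on the Bruhat-Tits tree. Since $t(G)=t(H)$, some $h\in H$ has eigenvalue ratio $\omega$ as in Lemma \ref{products}. Its powers are bounded. By Proposition \ref{finiteplace}, or the boundedness of $G$, and by \eqref{opnorm}, the operators $h^i$ with $0\leq i\leq n$ have $N$-norm $e^{O(n)}$.

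Let $y_0,\dots,y_n$ be the monomials in an eigenbasis of $h$. Lagrange interpolation and Lemma \ref{products} show that the eigenprojections onto the $y_j$ have $N$-norm $e^{O(n)}$. Choose $x\in H$ whose four entries in this basis are nonzero. The entries of $V_n(x)$ in positions $(0,j)$ and $(j,0)$ are monomials in those of $x$, up to a binomial coefficient, so they have absolute value at least $e^{-O(n)}$. Applying $x$ and then an eigenprojection shows that $N(y_j)$ and $N(y_0)$ agree up to a factor $e^{O(n)}$. So $N(\sum c_jy_j)$ agrees with $N(y_0)\max|c_j|$ up to such a factor, and $\Delta_n\leq e^{O(n)}$.

\emph{Case 2: $v$ is archimedean and $G$ is unbounded.} Then $t(H)$ is unbounded, so $H$ contains a classical Schottky group $H_0$ of rank two. A change of basis alters $\Delta_n$ by a factor $e^{O(n)}$, so we may assume that $\infty$ lies outside the closed Schottky discs. The limit set $\mathcal{L}\subset\Cp$ is uniformly perfect \cite{BP}, so its Green function is H\"older continuous (see \cite[Theorem 3.2]{KK}). By the Bernstein-Walsh inequality there is therefore a $\kappa>0$ such that polynomials $f$ of degree at most $n$ satisfy
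\[
|f(z)|\leq\exp\big(Cn\dist(z,\mathcal{L})^{1/\kappa}\big)\max_{\mathcal{L}}|f|.
\]
By Cauchy's estimate, the coefficients of $f$ are at most $e^{O(n)}\max_{\mathcal{L}}|f|$, and its Taylor coefficients $f_j(z)$ at $z$ satisfy
\begin{equation}\label{markov}
|f_j(z)|\leq Cn^{\kappa j}\max_{\mathcal{L}}|f|\qquad\text{if }\dist(z,\mathcal{L})\leq n^{-\kappa}.
\end{equation}

Put $y(z)=(ze_1+e_2)^n\in V_n$, and let $N^*$ be the norm dual to $N$ under the invariant form. Let $m_1$ be the maximum of $N(y(z))$ on $\mathcal{L}$, attained at $z_1$. Let $m_2$ be the maximum of $N^*(y(z))$ on $\mathcal{L}$, attained at $z_2$. The bound on coefficients gives $N\leq e^{O(n)}m_1\|\cdot\|$ and $N^*\leq e^{O(n)}m_2\|\cdot\|$. Thus $\Delta_n\leq e^{O(n)}m_1m_2$.

Choose $w',w$ with $N^*(w')=N(w)=1$, such that the polynomials $f(z)=\langle w',y(z)\rangle$ and $\tilde f(z)=\langle y(z),w\rangle$ satisfy $f(z_1)=m_1$ and $\tilde f(z_2)=m_2$. These values are their maximum moduli on $\mathcal{L}$. Let $h\in H_0$ be a reduced word of length $O(\log n)$, such that $h$ and $h^{-1}$ begin with the first $C\log n$ letters of the codes of $z_1$ and $z_2$ respectively. Put $z_+=h(\infty)$ and $z_-=h^{-1}(\infty)$, and let $s$ be the lower left entry of a determinant one lift of $h$. If $C$ is large, then
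\[
|z_+-z_1|\leq n^{-2\kappa},\qquad|z_--z_2|\leq n^{-2\kappa},\qquad|s|\geq n^{2\kappa},\qquad\|h\|=O(|s|).
\]
From $h(z)=z_+-s^{-2}(z-z_-)^{-1}$ we obtain
\[
\langle w',hw\rangle=\sum_{j=0}^n\binom{n}{j}^{-1}s^{n-2j}f_j(z_+)\tilde f_j(z_-).
\]
Indeed, both sides are linear in $w$, and for $w=y(z)$ this is Taylor's formula. By \eqref{markov}, the term with $j=0$ is $(1+o(1))s^nm_1m_2$, and the others sum to $o(|s|^nm_1m_2)$. So $|s|^nm_1m_2\leq2N(hw)$ for large $n$. By \eqref{opnorm} and Proposition \ref{infiniteplace},
\[
\log(m_1m_2)\leq\epsilon n|h|+O_\epsilon(n).
\]
Since $|h|=O(\log n)$ and $\epsilon$ is arbitrary, we are done.
\end{proof}

\section{Finiteness of supports}
\subsection{A rationality criterion}
The next lemma is a criterion of Borel-Dwork type \cite{Dw}. Divisibility of Hankel determinants is used in a similar way in work on Ruzsa's conjecture, see \cite{Del}.

\begin{lem}\label{rational}
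Let $\Lambda\colon K[X_1,\dots,X_d]\to K$ be linear. Suppose that for almost all $\pp$ it is given by integration against an $\OO$-valued measure on $\OO^d$. Suppose also that $\log|\Lambda(X^{\mathbf{m}})|_v\leq o(|\mathbf{m}|\log|\mathbf{m}|)$ at every place $v$, where $|\mathbf{m}|$ is the total degree. Then $\ker\Lambda$ contains an ideal of finite codimension.
\end{lem}
\begin{proof}
Let $I$ be the radical of the bilinear form $\Lambda(ff')$. It is an ideal contained in $\ker\Lambda$. Suppose that it has infinite codimension, and list the monomials in order of degree. Let $X^{\mathbf{m}_1},\dots,X^{\mathbf{m}_r}$ be the first $r$ monomials that are independent of their predecessors modulo $I$. Let $X^{\mathbf{n}_1},\dots,X^{\mathbf{n}_r}$ be the monomials $X^{\mathbf{n}}$ for which the column $(\Lambda(X^{\mathbf{m}_i+\mathbf{n}}))_i$ is independent of the preceding columns. Then
\[
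D=\det\big(\Lambda(X^{\mathbf{m}_i}X^{\mathbf{n}_j})\big)\neq0.
\]
By our choices, $D$ is unchanged if we add terms of lower degree to each $X^{\mathbf{m}_i}$ and $X^{\mathbf{n}_j}$. So we may replace $X^{\mathbf{m}}$ by $\mathbf{m}!\binom{X}{\mathbf{m}}$, which takes values in $\mathbf{m}!\,\ZZ_p$ on $\ZZ_p^d$. Hence $|D|_\pp\leq1$ for almost all $\pp$, and $|D|_\pp\leq\prod_i|\mathbf{m}_i!\,\mathbf{n}_i!|_\pp$ for almost all $\pp$ with $K_\pp=\QQ_p$. The exceptional set does not depend on $r$.

Let $E_0$ be the sum of the $2r$ degrees $l=|\mathbf{m}_i|,|\mathbf{n}_i|$, and let $E_1$ be the sum of the numbers $l\log l$. Since the $\mathbf{m}_i$ are distinct, $E_0\geq cr^{1+1/d}$ for large $r$. So $\log r!=O(E_0)$, and by convexity $E_1/E_0\to\infty$ as $r\to\infty$.

The $p$-adic valuation of $\mathbf{m}!$ is at least $|\mathbf{m}|/p-d$. By Mertens' theorem for $K$, the sum of $(\log p)/p$ over the primes $\pp$ with $K_\pp=\QQ_p$ and $p\leq l$ is $\log l+O(1)$. So the nonexceptional primes contribute at most $-E_1+O(E_0)$ to $\sum_v\log|D|_v$. Expanding the determinant shows that the finitely many other places contribute at most $\epsilon E_1+O_\epsilon(E_0)$, for any $\epsilon>0$. For large $r$ this contradicts the product formula.
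\end{proof}

\subsection{Application to the bimodules}
\begin{prop}\label{finite}
After enlarging $K$, there is a good prime at which all the measures $\mu_b$ and $\mu_{b'}$ have finite support.
\end{prop}
\begin{proof}
Inversion in $\PGL_2$ interchanges left and right actions and transposes the operators in \eqref{global}. It therefore interchanges the roles of $P$ and $Q$ in Propositions \ref{measures} and \ref{growth}, and it is enough to treat $Q$.

As $t(H)=t(G)$, we can choose $h\in H$ whose eigenvalue ratio $\omega$ is not a root of unity. Enlarge $K$ so that $h$ is diagonalizable over $K$, and choose an eigenvector $\xi$ with $h\xi^2=\omega\xi^2$. Fix a good prime $\pp$ at which $h$ is diagonalizable over $\OO$, and put $L=K_\pp$. The centralizer $T$ of $h$ in $\PGL_2(\OO)$ is isomorphic to $\OO^\times$.

\emph{Step 1: finitely supported measures on a cone.} Let $\mathcal{C}\subset V_2$ be the cone of multiples of squares. Fix $b\in P$ and $\xi_1,\xi_2\in K^2$ with $\langle\xi_2^2,b^{(2)}\xi_1^2\rangle\neq0$. For $b'\in Q$, let $\nu_{b'}$ be the pushforward of $\mu_b\times\mu_{b'}$ along
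\[
(z,z')\mapsto\langle\xi_2^2,z\xi_1^2\rangle\,z'\xi^2\in\mathcal{C}.
\]
This measure is defined at every good prime. At almost all primes it is $\OO$-valued and supported on $V_2(\OO)$. By \eqref{global},
\[
\int Y^m\,d\nu_{b'}(Y)=\langle\xi_2^{2m},b^{(2m)}\xi_1^{2m}\rangle\,b'^{(2m)}\xi^{2m}\in V_{2m}.
\]
On $\mathcal{C}$, a monomial of degree $m$ in the three coordinates of $Y$ equals a coordinate of $Y^m$ times a rational number of height $e^{O(m)}$. So integration against $\nu_{b'}$ defines a $K$-valued functional on polynomials that is independent of the prime. By Proposition \ref{growth}, Lemma \ref{rational} applies to it. Polynomials are dense in the continuous functions, so $\nu_{b'}$ is annihilated by an ideal of finite codimension. It therefore has finite support, in particular at our fixed prime.

\emph{Step 2: an intertwining element.} The map $b'\mapsto\nu_{b'}$ commutes with $G$, and it turns right multiplication by $h$ into dilation by $\omega$. Some $\nu_{b'}$ has nonzero first moment. Restricting to a suitable orbit $\Omega\subset\mathcal{C}(L)\setminus\{0\}$ of $G\times\langle\omega\rangle$, we get a nonzero map
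\[
\Phi\colon Q\otimes L\to L[\Omega]
\]
with the same equivariance. Let $Y\in\Omega$. The group $G$ acts freely on $\Omega$.

If the stabilizer of $Y$ in $G\times\langle\omega\rangle$ were trivial, then the points $\omega^iY$, $i\in\ZZ$, would form an $L[G]$-basis of $L[\Omega]$. The image of $\Phi$ is finitely generated, so it would involve only finitely many of them. This is impossible, as the image is nonzero and stable under dilation.

So $gY=\omega^jY$ for some $g\in G$ and some least $j\geq1$, and $Y,\dots,\omega^{j-1}Y$ is an $L[G]$-basis. A nonzero coordinate $\phi$ of $\Phi$ satisfies $\phi(b'h^j)=\phi(b')g$. By duality $\phi(b')=b'b_0$ for some nonzero $b_0\in P\otimes L$, and then
\[
h^jb_0=b_0g.
\]
This element plays the part of Popa's intertwining bimodules in \cite{IPV}.

\emph{Step 3: the support of $\mu_{b_0}$.} We count orbits, as in \cite{Ard}. Replace $(h^j,g)$ by a power, so that the action $z\mapsto h^jzg^{-1}$ extends to an action of $\ZZ_p$ on $\PGL_2(\OO)$. This action preserves $\mu_{b_0}$. A point with nontrivial stabilizer conjugates $g^{p^i}$ to $h^{jp^i}$ for all large $i$. So all such points lie in a single coset $Tz_0$.

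An open compact set disjoint from $Tz_0$ is stable under an open subgroup of $\ZZ_p$, which acts freely on it. For every $i$, the set is then a disjoint union of $p^i$ translates of an open compact set. Since $\mu_{b_0}$ is bounded, it has measure zero. Thus $\mu_{b_0}=\vartheta*z_0$ for a measure $\vartheta$ on $T$.

We claim that $\vartheta$ is not a zero divisor among measures on $T$. Since $T\cong(\OO/p)^\times\times\ZZ_p^{[L:\QQ_p]}$, this algebra is a product of domains, cut out by the idempotents $e_\chi$ of the characters of $(\OO/p)^\times$. Suppose that $\vartheta*e_\chi=0$, and choose $b'$ with $a=b'b_0\neq0$. Then $a*z_0^{-1}*e_\chi=0$. So $a\in L[G]$ kills a fixed positive proportion of the regular representation of every $\PGL_2(\OO/p^r)$. Embedding the field generated by its coefficients in $\Cp$, we contradict \eqref{kernel}.

\emph{Step 4: conclusion.} For any $b'$, the measure $\mu_{b'}*\vartheta=(b'b_0)*z_0^{-1}$ has finite support. Choose a continuous section, so as to write $\PGL_2(\OO)=Z\times T$ with $Z=\PGL_2(\OO)/T$. Let $Z'\subset Z$ be open and compact, and disjoint from the image of that finite support. Restrict $\mu_{b'}$ to $Z'\times T$ and push it forward to $T$. The resulting measure is killed by $\vartheta$, so it vanishes. As $Z'$ is arbitrary, $\mu_{b'}$ is supported on finitely many cosets $zT$.

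Now choose $h_1\in H$ not preserving the pair of fixed points of $h$. The same conclusion for $b'h_1$ shows that $\mu_{b'}$ is supported on finitely many left cosets of $h_1Th_1^{-1}$. Since $T\cap h_1Th_1^{-1}$ is trivial, the support is finite.
\end{proof}

\section{Main results}
\subsection{Algebraic coefficients}
\begin{prop}\label{overQbar}
Every Morita equivalence between $\Qb[H]$ and $\Qb[G]$ is standard.
\end{prop}
\begin{proof}
We twist by a character as in Section 2. By Propositions \ref{measures} and \ref{finite}, we may regard $P_L=P\otimes L$ and $Q_L=Q\otimes L$ as sub-bimodules of the abstract group algebra $L[\PGL_2(L)]$, with $P_LQ_L=L[H]$ and $Q_LP_L=L[G]$.

Let $z\in\supp b$ and $z'\in\supp b'$. Since $\PGL_2$ has trivial centre, for $g$ outside a proper Zariski closed subset, the products $z_1gz_1'$ with $z_1\in\supp b$ and $z_1'\in\supp b'$ are all distinct. For such $g\in G$, the relation $bgb'\in L[H]$ gives $zgz'\in H$. By Zariski density, every element of $G$ is a quotient $g_1g_2^{-1}$ of two such elements. Hence $zGz^{-1}\subset H$, and then $zz'\in H$. Symmetrically, $z'Hz'^{-1}\subset G$ and $z'z\in G$.

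It follows that $H=zGz^{-1}$. As $z$ and $z'$ were arbitrary points of the supports, we also get $P_L\subset zL[G]$ and $Q_L\subset L[G]z^{-1}$. So $z^{-1}P_L$ and $Q_Lz$ are ideals of $L[G]$ whose product is $L[G]$, and therefore $P_L=zL[G]$.

Put $\alpha(h)=z^{-1}hz$. The equations $hu=u\alpha(h)$, for $h$ in a finite generating set, are linear over $K$. Their solution space in $P_L$ is $Lz$. So they have a nonzero solution in $P$, and it is a free generator because it is one over $L$.
\end{proof}

\subsection{Arbitrary coefficients}
To pass from specializations to the generic point, we need a uniform bound on the support of the generator. Fix $o\in\mathbb{H}^3$, and put $r(a)=\max\{\dist(o,go):g\in\supp a\}$.

\begin{lem}\label{radius}
There are a finite set $\Sigma\subset G$ and a constant $C$ such that, for all nonzero $a,a'\in\Qb[G]$, some $s\in\Sigma$ satisfies $r(asa')\geq r(a)+r(a')-C$.
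\end{lem}
\begin{proof}
Fix two disjoint closed discs in the sphere of directions at $o$. For $D,D'$ among them, say that $s$ has type $(D,D')$ if the directions of $so$ and $s^{-1}o$ lie in $D$ and $D'$. Any direction makes a definite angle with one of the two discs. So there is a constant $C$ such that, given $g,g'$, there is a type for which all $s$ of that type with $r(s)\geq C$ satisfy
\[
r(gsg')\geq r(g)+r(s)+r(g')-C.
\]
Take $g,g'$ to realize $r(a),r(a')$. Suppose that $gsg'=g_1sg_1'$ with $g_1\in\supp a$ and $g_1'\in\supp a'$. The two broken geodesics from $o$ to $gsg'o$ are both within $C$ of minimal length, and the lengths of their corresponding segments differ by at most $C$. So their corresponding vertices are a bounded distance apart. This means that $g^{-1}g_1$ and $s^{-1}g^{-1}g_1s$ lie in a finite set $B$ that depends only on $C$.

The elements $s$ that conjugate a nontrivial element of $B$ into $B$ lie in finitely many cosets of cyclic groups. On the other hand, the pairs $(so,s^{-1}o)$ accumulate at every pair of points at infinity. So for each of the four types we can choose an $s$ with $r(s)\geq C$ outside these cosets. For this $s$ we have $g_1=g$, and the term $gsg'$ does not cancel.
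\end{proof}

\begin{thm}\label{main}
Let $M$ be a closed oriented hyperbolic 3-manifold, let $k$ be a field of characteristic zero, and let $H$ be any group. Then every Morita equivalence between $k[H]$ and $k[\pi_1(M)]$ is standard. In particular, if one exists then $H\cong\pi_1(M)$.
\end{thm}
\begin{proof}
Twist so that $F$ preserves the trivial module. By Lemma \ref{spreadout}, the equivalence is given by an isomorphism $\psi\colon S[H]\to e\Mat_m(S[G])e$, for a finitely generated $\QQ$-algebra $S\subset k$. By Proposition \ref{overQbar}, its specialization at any $\Qb$-point of $S$ has the form $h\mapsto u\alpha(h)u'$. Here $\alpha\colon H\to G$ is an isomorphism, $u$ is a column and $u'$ is a row.

By Mostow rigidity $\Out(G)$ is finite, so we may take $\alpha$ from a fixed finite list. Apply Lemma \ref{radius} to the entries of $u$ and $u'$. The supports of the specializations of $\psi(\alpha^{-1}(s))$, for $s\in\Sigma$, are uniformly bounded. So $u$ and $u'$ are supported in a ball that does not depend on the point.

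One $\alpha$ occurs for a Zariski dense set of points. The equations $\psi(h)u=u\alpha(h)$, for $h$ in a finite generating set containing $1$ and for $u$ supported in our ball, form a finite homogeneous linear system over $S$. It has nonzero solutions at a dense set of points, so it has a nonzero solution $u$ over $k$. In the same way, $u'\psi(h)=\alpha(h)u'$ has a nonzero solution over $k$.

The matrix $uu'$ is nonzero, since $k[G]$ is a domain. It is central in $e\Mat_m(k[G])e$, whose centre is $k$. After rescaling, $uu'=e$. So $u$ generates $P$, and it does so freely because $k[G]$ is a domain.
\end{proof}

\subsection{Consequences}
\begin{cor}
Let $X$ be a connected CW complex. If the categories of local systems of $k$-vector spaces on $X$ and on $M$ are equivalent as $k$-linear categories, then $\pi_1(X)\cong\pi_1(M)$. If $X$ is a closed hyperbolic 3-manifold, then it is isometric to $M$.
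\end{cor}
\begin{proof}
Combine Morita's theorem, Theorem \ref{main} and Mostow rigidity.
\end{proof}

\begin{cor}
If a subgroup of $k[G]^\times$ is a $k$-basis of $k[G]$, then it is conjugate by a unit to $\{\chi(g)g:g\in G\}$, for a character $\chi$. Furthermore
\[
\Pic_k(k[G])\cong\Out_k(k[G])\cong\Hom(G,k^\times)\rtimes\Isom(M).
\]
\end{cor}
\begin{proof}
For the first statement take $P=k[G]$, whose generators are the units. For the second, Theorem \ref{main} shows that $\Hom(G,k^\times)\rtimes\Out(G)$ maps onto the Picard group, through its subgroup $\Out_k(k[G])$. Suppose that $(\chi,\alpha)$ is in the kernel. The trivial module gives $\chi=1$. There is then a unit $u$ with $gu=u\alpha(g)$ for all $g$. Its support is finite, so $\alpha$ agrees with an inner automorphism on a finite index normal subgroup. That subgroup has trivial centralizer, so $\alpha$ is inner. Finally, $\Out(G)\cong\Isom(M)$.
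\end{proof}

\section{Future directions}
\subsection{Derived equivalences}
Theorem \ref{main} concerns the abelian category of local systems. Its literal analogue for derived categories is false. If $M$ is a rational homology sphere, then the trivial local system is a spherical object, and the twist along it is not a shift of a standard equivalence. We expect that the manifold is nevertheless determined.
\begin{conj}
If $k[H]$ is derived equivalent to $k[\pi_1(M)]$, then $H\cong\pi_1(M)$.
\end{conj}
Our argument does not prove this. The first obstacle is in Section 3, since Theorem \ref{bbi} applies to representations and has no known counterpart for complexes.

\subsection{Other manifolds}
The Borel class was used only to recognize the algebraic representations of the ambient Lie group. For hyperbolic manifolds of higher dimension we know no substitute for it. For locally symmetric manifolds of higher rank, superrigidity is a natural candidate, and it would be interesting to carry out Sections 4--6 in that setting.

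\begin{thebibliography}{BRW}
\bibitem[Ard]{Ard} K. Ardakov, \emph{The centre of completed group algebras of pro-$p$ groups}, Doc. Math. 9 (2004).
\bibitem[BLR]{BLR} A. Bartels, W. L\"uck and H. Reich, \emph{The K-theoretic Farrell-Jones conjecture for hyperbolic groups}, Invent. Math. 172 (2008).
\bibitem[BP]{BP} A. Beardon and Ch. Pommerenke, \emph{The Poincar\'e metric of plane domains}, J. London Math. Soc. 18 (1978).
\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. 167 (2008).
\bibitem[BRW]{BRW} S. Boyer, D. Rolfsen and B. Wiest, \emph{Orderable 3-manifold groups}, Ann. Inst. Fourier 55 (2005).
\bibitem[BBI]{BBI} M. Bucher, M. Burger and A. Iozzi, \emph{The bounded Borel class and 3-manifold groups}, Duke Math. J. 167 (2018), arXiv:1412.3428.
\bibitem[Dav]{Dav} B. Davison, \emph{Superpotential algebras and manifolds}, Adv. Math. 231 (2012).
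\bibitem[Del]{Del} \'E. Delaygue, \emph{On Ruzsa's conjecture on congruence preserving functions}, arXiv:2502.13068.
\bibitem[Dz]{Dz} T. Delzant, \emph{Sur l'anneau d'un groupe hyperbolique}, C. R. Acad. Sci. Paris 324 (1997).
\bibitem[Dw]{Dw} B. Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. 82 (1960).
\bibitem[Gar]{Gar} G. Gardam, \emph{Non-trivial units of complex group rings}, arXiv:2312.05240.
\bibitem[Gin]{Ginz} V. Ginzburg, \emph{Calabi-Yau algebras}, arXiv:math/0612139.
\bibitem[Har]{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).
\bibitem[Her]{Her} M. Hertweck, \emph{Units of $p$-power order in principal $p$-blocks of $p$-constrained groups}, J. Algebra 464 (2016), arXiv:math/0612434.
\bibitem[Hig]{Hig} G. Higman, \emph{The units of group-rings}, Proc. London Math. Soc. 46 (1940).
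\bibitem[IPV]{IPV} A. Ioana, S. Popa and S. Vaes, \emph{A class of superrigid group von Neumann algebras}, Ann. of Math. 178 (2013).
\bibitem[Jol]{Jol} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).
\bibitem[KK]{KK} S. Kalmykov and L. Kovalev, \emph{Continuity of logarithmic capacity}, arXiv:2105.09771.
\bibitem[KL]{KL} D. Kielak and M. Linton, \emph{Group rings of three-manifold groups}, arXiv:2303.15907.
\bibitem[KR]{KR} S. Kionke and J. Raimbault, \emph{On geometric aspects of diffuse groups}, with an appendix by N. Dunfield, Doc. Math. 21 (2016).
\bibitem[Lod]{Lod} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.
\bibitem[LLR]{LLR} D. Long, A. Lubotzky and A. Reid, \emph{Heegaard genus and property $\tau$ for hyperbolic 3-manifolds}, J. Topol. 1 (2008), arXiv:0709.0101.
\bibitem[LZ]{LZ} A. Lubotzky and E. Zelmanov, \emph{Dimension expanders}, J. Algebra 319 (2008).
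\bibitem[MS]{MS} S. Montgomery and L. Small, \emph{Fixed rings of Noetherian rings}, Bull. London Math. Soc. 13 (1981).
\bibitem[Sha]{Sha} J. Shalika, \emph{Representation of the two by two unimodular group over local fields}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
\bibitem[Wei]{Wei} B. Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. 120 (1984).
\bibitem[Xu]{Xu} X. Xu, \emph{Profinite rigidity in lattices of $\PSL(2,\Cp)$}, arXiv:2608.07350.
\end{thebibliography}
\end{document}
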